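\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\AS}{AS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\qed}{\hfill$\square$\medskip}

\newtheorem{thm}{Theorem}[section]
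\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}

\begin{document}

\title{Uniform semistable reduction for $\ell$-adic local systems\\ with bounded ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $\ell$-adic local systems of bounded rank and bounded ramification on a smooth variety of characteristic $p$ become tame on alterations which belong to one family of finite type. On an affine variety, finite \'etale covers suffice. The dimension, the rank and $p$ are arbitrary, and the family does not depend on $\ell$.
\end{abstract}

\section{Introduction}

\subsection{Boundedness}

\subsubsection{Boundedness for flat connections}

Mochizuki \cite{Mo} recently proved that the algebraic flat connections of bounded rank and bounded irregularity on a smooth complex variety form a bounded family, as Esnault and Langer had asked. The core of his result is a uniform resolution of turning points \cite[Theorem 1.11]{Mo}. There is a family of modifications, parametrized by a scheme of finite type, such that each of these connections has good formal structure on one of its members.

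The subject has an older counterpart in characteristic $p$, where wild ramification takes the place of irregularity. Over a finite field, Deligne proved that there are only finitely many irreducible $\ell$-adic local systems of bounded rank and bounded ramification, up to twist \cite{EK}. Over an algebraically closed field, finiteness fails for two reasons. The tame part varies over the coefficient field, and it has arbitrarily large monodromy groups. The wild part varies over the ground field, as Artin--Schreier sheaves show. The counterpart of Mochizuki's theorem is the assertion that the wild part is of finite type. This is what we prove.

\subsubsection{Boundedness for $\ell$-adic local systems}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $U$ be a smooth connected $k$-variety. A \emph{local system} is a lisse sheaf of finite rank over $\overline{\QQ}_\ell$ or $\overline{\FF}_\ell$, for any prime $\ell\neq p$.

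Let $X$ be a normal compactification of $U$, and let $D$ be an effective Cartier divisor supported in $X\setminus U$. A local system has \emph{ramification bounded by $D$} if, on every smooth projective curve $\overline C\to X$ which meets $U$, its Swan divisor is at most the pull-back of $D$. We write $\Loc(X,D,r)$ for the class of all such local systems of rank at most $r$, for all $\ell$ together.

An \emph{snc alteration} of $U$ is a proper, surjective, generically \'etale morphism $U'\to U$, where $U'$ is the complement of a simple normal crossing divisor in a smooth connected projective variety. A \emph{family of snc alterations} consists of a $k$-scheme $S$ of finite type, a smooth projective morphism $X_S\to S$ with a relative simple normal crossing divisor $H_S$, and a morphism $X_S\setminus H_S\to U$ which restricts to an snc alteration $U_s\to U$ for every $s\in S(k)$.

The next two theorems are special cases of Theorem \ref{thm:general}.

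\begin{thm}\label{thm:A}
For every $(X,D,r)$ there is a family of snc alterations $(U_s\to U)_{s\in S}$ such that each $L\in\Loc(X,D,r)$ becomes tame on $U_s$ for some $s\in S(k)$.
\end{thm}

\begin{thm}\label{thm:B}
Suppose that $U$ is affine. There are a $k$-scheme $S$ of finite type and a finite \'etale cover of $U\times S$ such that each $L\in\Loc(X,D,r)$ becomes tame on its fiber over some $s\in S(k)$. In particular, each $L$ becomes tame on a finite \'etale cover of $U$ whose degree is bounded in terms of $(X,D,r)$.
\end{thm}

Here ``tame'' has its full meaning: tame along every divisor of every normal compactification, or equivalently on every curve. Theorem \ref{thm:general} is a criterion. A class of local systems of bounded rank becomes tame in a family of finite type if and only if its Swan conductors are bounded on each family of curves. Our proof gives no effective bounds.

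\subsubsection{Consequences}

The Swan conductor of $L$ on a curve grows with the order of contact between the curve and $D$. The wild inertia group does not.

\begin{cor}\label{cor:inertia}
There is $N=N(X,D,r)$ with the following property. For every $L\in\Loc(X,D,r)$, the wild inertia group of any valuation of $k(U)/k$, and that of any point at infinity of any smooth curve $C\to U$, act on $L$ through groups of order at most $N$.
\end{cor}

For $s\in S(k)$ as in Theorem \ref{thm:A}, let $\Pi_s$ be the quotient of $\pi_1(U)$ by the closed normal subgroup generated by the wild inertia groups of $U_s$.

\begin{cor}\label{cor:groups}
Every $L\in\Loc(X,D,r)$ is a representation of some $\Pi_s$. The groups $\Pi_s$ are topologically generated by a bounded number of elements.
\end{cor}

Thus $S$ plays the role of a space of irregular types, and $\Pi_s$ that of a wild fundamental group. We also obtain a uniform version, up to tame ramification, of Kedlaya's semistable reduction theorem \cite{Ke2}.

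\begin{cor}\label{cor:isoc}
Let $k=\overline{\FF}_p$. Consider the overconvergent $F$-isocrystals on $U$, defined over arbitrary finite subfields of $k$, whose rank is at most $r$ and whose irregularity on curves is bounded by $D$. There is a family of snc alterations such that each of them, pulled back to some $U_s$, has irregularity zero on every curve.
\end{cor}

The closest earlier result is due to Esnault and Srinivas \cite[Theorem 1.1]{ES}. They construct a generically \'etale cover of bounded degree on which $L$ is tame outside a closed subset of codimension two of a normal compactification. Their theorem does not control the divisors lying over that subset, and it does not place the covers in a family of finite type. Hu and Teyssier bounded the Betti numbers of the members of $\Loc(X,D,r)$ in \cite{HT1}, and studied their characteristic cycles and Lefschetz properties in \cite{HT2}. We use their bound on the affine plane.

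\subsection{Outline for Theorem \ref{thm:A}}

\subsubsection{Sequences and valuations}

We work with a sequence of local systems $L_i$ and an ultrafilter. A sequence of covers of bounded complexity is then a single cover over the ultraproduct of the ground fields. By compactness, it suffices to treat one sequence of valuations at a time. Such a sequence induces a valuation $v$, possibly of high rank, on a countable function field. If the residue field of $v$ is transcendental, the assertion follows from the theorem in lower dimension.

\subsubsection{Discs and annuli}

Otherwise we fiber $U$ in curves, so that $v$ lies in a shrinking system of non-archimedean discs or annuli. The main step shows that no cohomology is concentrated in the intersection of this system. For annuli, this follows from convexity of the Swan conductor.

For discs we use the Fourier transform. Cohomology concentrated near a point $a$ makes the Artin--Schreier sheaf of $a\xi$ appear in the Fourier transform, at a valuation of smaller transcendence defect. By induction, this sheaf becomes tame on a cover of bounded complexity. A rigidity property then forces $a$ to have bounded complexity, which contradicts the nature of $v$.

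Once this cohomology vanishes, the monodromy group has the same low-degree tensor invariants as a solvable subgroup. Its wild part can then be removed by Artin--Schreier covers.

\subsubsection{Sources of the method}

Localization at valuations, induction on the transcendence defect, and the search for characters in $\End L$ come from Kedlaya's work on a single $F$-isocrystal \cite{Ke2}. Temkin \cite{Te} uses a similar induction. The use of ultraproducts to prove bounds follows \cite{DS}. We rely on Kuhlmann's structure theorems for valued function fields \cite{Ku1,Ku2} and on Huber's Euler characteristic formula \cite{Hu}. The polynomial in \S\ref{ss:etale} is a variant of the device of Abhyankar and Kedlaya \cite{Ke1} for producing \'etale covers.

\section{Bounded sequences of local systems}

\subsection{Preliminaries}

\subsubsection{Tameness}

Reducing a $\overline{\QQ}_\ell$-local system modulo $\ell$ changes neither its Swan conductors nor the images of its wild inertia groups. We therefore use $\overline{\FF}_\ell$-coefficients from now on, so that monodromy groups are finite. We write $\AS(f)$ for the Artin--Schreier sheaf of a function $f$. On a smooth curve, $\Sw(L)$ is the sum of the Swan conductors at infinity.

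Let $K=k(U)$. A valuation of $K^{\alg}$ is \emph{divisorial} if it extends the order along a prime divisor on a normal model of $K$. Let $K'\subset K^{\alg}$ be finite over $K$. We say that $L$ is \emph{tame at $v$ over $K'$} if the inertia group of $v$ over $K'$ acts through a group of order prime to $p$. We say that $K'$ \emph{tamifies} $L$ if this holds for all divisorial $v$, and that $L$ is \emph{tame} if $K$ tamifies it. Tameness is equivalent to tameness on all smooth curves \cite[Theorem 4.4]{KS}.

Purely inseparable extensions do not affect these notions. By \cite[Theorem 4.1]{dJ}, if $K'$ tamifies $L$, then $L$ becomes tame on an snc alteration which can be chosen to depend only on $K'$.

We use Abhyankar's lemma in the following form. Let $H$ be a simple normal crossing divisor in a smooth variety $Y$, and let $L$ be a local system on $Y\setminus H$ which is tame along the components of $H$. If $R$ is a valuation ring and $\Spec R\to Y$ sends the generic point outside $H$, then the pull-back of $L$ is tame for $R$.

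\subsubsection{Three known results}

A \emph{curve fibration} is a morphism $f:Y\to S$ of the following kind. The base $S$ is smooth, connected and affine, and $Y=\overline Y\setminus Z$. Here $\overline Y\to S$ is a smooth projective curve with geometrically connected fibers, and $Z\neq\emptyset$ is finite and flat over $S$. The morphism $f$ is affine.

\begin{description}
\item[(F1)] Let $H$ be a reduced divisor in a smooth projective variety, let $L$ be a local system on its complement, and let $C$ be a general linear section of dimension one. At each point of $C\cap H$, the largest slope of $L|_C$ equals the largest Abbes--Saito slope of $L$ along the corresponding component of $H$, both in the non-logarithmic numbering. In particular, $L$ is tame along $H$ if and only if $L|_C$ is tame \cite[Corollary 3.9]{Sa}.
\item[(F2)] The Betti numbers of a local system on $\Aff^2_k$ are bounded in terms of its rank and its largest slope along the line at infinity, independently of $k$ and $\ell$ \cite[\S6]{HT1}.
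\item[(F3)] For a local system $L$ on a curve fibration, $s\mapsto\chi_c(Y_s,L)$ is upper semicontinuous. The sheaves $R^qf_!L$ are lisse on any open set where this function is constant \cite{La}.
\end{description}

\subsection{Sequences}

Fix a non-principal ultrafilter on $\mathbb N$. ``Almost all $i$'' refers to this ultrafilter. Fix algebraically closed fields $k_i$ of characteristic $p$ and primes $\ell_i\ne p$. Let $k^*$ be the ultraproduct of the $k_i$. It is algebraically closed and uncountable.

A variety, morphism or function field over $k^*$ involves finitely many coefficients. Lifting them gives a corresponding object over $k_i$ for almost all $i$, which we mark with the index $i$. Smoothness, irreducibility, degrees and other constructible properties hold over $k^*$ if and only if they hold for almost all $i$. Statements about sequences are always meant for almost all $i$. In particular, a bounded sequence of integers is constant.

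\begin{df}
Let $U$ be a smooth $k^*$-variety. A sequence $L=(L_i)$ of $\overline{\FF}_{\ell_i}$-local systems on $U_i$ is \emph{bounded} if the ranks are bounded and, for every smooth $k^*$-curve $C\to U$, the numbers $\Sw(L_i|_{C_i})$ are bounded.
\end{df}

Bounded sequences are stable under pull-back, direct sums, tensor products, duals and subquotients. By the Grothendieck--Ogg--Shafarevich formula, they are stable under finite \'etale direct images. For $f\in\cO(U)$, the sequence $\AS(f)$ is bounded.

\begin{lem}\label{lem:surface}
If $L$ is bounded and $\dim U=2$, then $\chi_c(U_i,L_i)$ is bounded.
\end{lem}
\pf
Removing a curve changes $\chi_c$ by a bounded amount. We may thus assume that $U$ is finite \'etale over $\Aff^2$ \cite{Ke1}, and after a direct image that $U=\Aff^2$. Choose a general line for each $i$. These lines form a $k^*$-curve, so the slopes of $L_i$ on them are bounded. Now apply (F1) and (F2).
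\qed

\subsection{Direct images}

\begin{prop}\label{prop:direct}
Let $f:Y\to S$ be a curve fibration over $k^*$, and let $L$ be bounded on $Y$. There is a dense open subset $S^\circ\subset S$ such that the sheaves $R^qf_!L_i$ are lisse on $S_i^\circ$ and form bounded sequences.
\end{prop}
\pf
Write $R^q=R^qf_!L_i$ and $\chi_s=\chi_c(Y_{i,s},L_i)$. We have $R^0=0$. The generic ranks of $R^1$ and $R^2$ are bounded, because a sequence of general fibers is a $k^*$-curve.

Let $T\to S$ be a smooth connected $k^*$-curve, and let $\eta$ be the generic point of $T_i$. The Grothendieck--Ogg--Shafarevich formula gives
\begin{equation}\label{eq:GOS}
\sum_{t\in T_i}(\chi_t-\chi_\eta)+\Sw(R^1_\eta)
=\chi_c(Y_{T_i},L_i)-\chi_c(T_i)\chi_\eta+\Sw(R^2_\eta).
\end{equation}
On a generically \'etale multisection of $Y_T\to T$, the pull-back of $R^2_\eta$ is a quotient of the restriction of $L_i$. Hence $\Sw(R^2_\eta)$ is bounded. By Lemma \ref{lem:surface}, the right side of (\ref{eq:GOS}) is bounded. By (F3), all terms on the left are non-negative. So $\Sw(R^1_\eta)$ and the number of points with $\chi_t\neq\chi_\eta$ are bounded.

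Let $J_i\subset S_i$ be the closed set where $\chi_s$ exceeds its generic value. We claim that it has pure codimension one. Suppose that $s$ is a geometric generic point of $J_i$ of codimension $c\geq2$, and let $S'$ be the punctured strict localization at $s$. Since $f$ is affine, Artin's vanishing theorem shows that $Rf_!L_i[\dim S+1]$ lies in non-negative perverse degrees. So the costalk of $Rf_!L_i$ at $s$ vanishes in degrees $\le c$. Therefore
\[
R^1_s\simeq H^1(S',Rf_!L_i),\qquad R^2_s\hookrightarrow H^2(S',Rf_!L_i).
\]
By purity of the branch locus, $S'$ is simply connected. The lisse sheaves $R^q|_{S'}$ are thus constant, and their $H^1$ vanishes. It follows that $\dim R^1_s$ equals the generic rank of $R^1$, and that $\dim R^2_s$ is at most the generic rank of $R^2$. This contradicts $s\in J_i$.

Embed $S$ in an affine space. For each $i$, choose a general linear section $T_i\subset S_i$ of dimension one. It meets $J_i$ in $\deg J_i$ points, and these sections form a $k^*$-curve. Hence $\deg J_i$ is bounded. So $J_i$ lies in the zero set of a polynomial of bounded degree which does not vanish on $S_i$. These polynomials define $S^\circ$. We have already bounded the Swan conductors on curves.
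\qed

\subsection{The theorem for sequences}

\subsubsection{Statement}

\begin{thm}\label{thm:seq}
Let $L$ be a bounded sequence on a smooth connected $k^*$-variety $U$. There is a finite extension $K'$ of $k^*(U)$ such that $K_i'$ tamifies $L_i$ for almost all $i$.
\end{thm}

We use induction on $n=\dim U$. The case $n=0$ is empty, and $n=1$ is treated next. The induction step occupies \S\ref{sec:places} and \S\ref{sec:local}, with tools from \S\ref{sec:discs}.

\subsubsection{The case of curves}

Fix a point at infinity and a local parameter $t\in k^*(U)$ there. Let $r$ be the rank. Write the image of the inertia group in $\GL(L_i)$ as $P\rtimes\mu$, where $P$ is a $p$-group and $\mu$ is cyclic of order prime to $p$.

Representations of $P$ are monomial, so $P$ has an abelian subgroup of index at most $r!$. By the Chermak--Delgado theorem, it has a characteristic abelian subgroup $A$ of index at most $(r!)^2$. The group $\mu$ permutes the characters of $A$ occurring in $L_i$. So a subgroup $\mu'\subset\mu$ of index at most $r!$ centralizes $A$. The fixed field of $A\times\mu'$ has bounded degree, and the slopes of $L_i$ over it remain bounded. A character of order $p^e$ on wild inertia has Swan conductor at least $p^{e-1}$. Hence $A$, and therefore $P$, has bounded order.

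The fixed field of $\mu$ now has bounded degree and bounded slopes over $k_i(\!(t)\!)$, so it has bounded discriminant. By Krasner's lemma, it is generated by a root of an Eisenstein polynomial whose coefficients are polynomials in $t$ of bounded degree. These give one polynomial over $k^*[t]$. The splitting field over $k^*(U)$ of these polynomials, for all points at infinity, tamifies $L$.
\qed

\section{Local systems on discs and annuli}\label{sec:discs}

\subsection{The Swan function}

In this section $F$ is an algebraically closed field of characteristic $p$, complete for a non-trivial real absolute value. We use the \'etale cohomology of Berkovich spaces \cite{Be}.

Let $C$ be a smooth connected affine $F$-curve. Let $\Omega\subset C^{\an}$ be an open set which a function $z\in\cO(C)$ maps isomorphically onto a disc $\{|z|<\rho\}$ or an annulus $\{\rho_1<|z|<\rho_2\}$, with radii in $|F^\times|$. Let $V$ be a local system on $C$, and let $G_\Omega\subset\GL(V)$ be its monodromy group on $\Omega$. We regard a representation $M$ of $G_\Omega$ as a local system on $\Omega$.

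For $t\in\log|F^\times|$, let $\eta_t$ be the Gauss point of radius $e^t$. Let $y$ be a point above $\eta_t$ in the Galois cover defined by $V$. Its inertia group $I$ is a $p$-group, because $|F^\times|$ is divisible. Put
\begin{gather}
\delta(g)=-\log\sup\bigl\{|gh-h| : h\in\cH(y),\ |h|\le1\bigr\},\qquad I_s=\{g\in I:\delta(g)\geq s\},\notag\\
\sigma_M(t)=\int_0^\infty|I_s|\,\codim M^{I_s}\,ds.\label{eq:swan}
\end{gather}
This is additive in $M$, and it vanishes exactly when $I$ acts trivially. For a Laurent polynomial $f=\sum_{p\nmid m}c_mz^m$, one has
\begin{equation}\label{eq:AS}
\sigma_{\AS(f)}(t)=\max\Bigl(0,\ \max_m(\log|c_m|+mt)\Bigr).
\end{equation}

By semistable reduction, the cover is a disjoint union of annuli over a sufficiently thin annulus at an end of $\Omega$. We write $G_\partial$ for the monodromy group of this thin annulus. It is an extension of a cyclic group of order prime to $p$ by a $p$-group $P$. The group $P$ is the inertia group at the points $\eta_t$ of the thin annulus.

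\begin{prop}[Huber]\label{prop:huber}
The number $\sigma_M(t)$ can be computed with any Galois cover through whose inertia group the inertia action on $M$ factors. The function $\sigma_M$ extends to a continuous piecewise linear function with integer slopes. For discs and annuli contained in $\Omega$, with radii in $|F^\times|$,
\[
\chi_c\bigl(\{|z|<e^t\},M\bigr)=\rank M-\sigma_M'(t-),\qquad
\chi_c\bigl(\{e^{t_1}<|z|<e^{t_2}\},M\bigr)=\sigma_M'(t_1+)-\sigma_M'(t_2-).
\]
\end{prop}

This is the Grothendieck--Ogg--Shafarevich formula of \cite[\S4, \S10]{Hu}, written in terms of $\sigma_M$. Indeed, if $u$ is a coordinate on a thin annulus upstairs, then $\delta(g)=-\log|gu/u-1|$. Huber's Swan character records the exponent of the dominant monomial of $gu/u-1$, so his conductors are the one-sided slopes of $\sigma_M$. See also \cite[\S3.3]{Ra}, \cite[\S2]{We} and \cite{Ba}.

\begin{lem}\label{lem:convex}
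The function $\sigma_M$ is convex. Suppose that it is defined and zero for $t\ll0$, as is the case on a disc. Then it is non-decreasing, and $\sigma_M(t)=0$ for $t\le t_0-\sigma_M(t_0)$, for any $t_0$.
\end{lem}
\pf
On an annulus, the constant sheaf has $\chi_c=0$. A non-trivial irreducible local system has $H^0_c=H^2_c=0$, so it has $\chi_c\le0$. This gives convexity. Under the extra hypothesis, the slope is at least $1$ wherever $\sigma_M>0$.
\qed

\subsection{Monodromy groups}

We say that $M$ satisfies $(*)$ on $\Omega$ if either $\Omega$ is a disc and $H^1_c(\Omega,M)=0$, or $\Omega$ is an annulus and $\sigma_M$ is linear.

\begin{lem}\label{lem:ends}
If $M$ is self-dual and satisfies $(*)$, then $M^{G_\partial}=M^{G_\Omega}$ for each end.
\end{lem}
\pf
There is an exact sequence $0\to M^{G_\Omega}\to\bigoplus_{\rm ends}M^{G_\partial}\to H^1_c(\Omega,M)$. This settles the disc. On an annulus we have $\chi_c=0$, so duality gives $h^1_c=h^2_c=\dim M^{G_\Omega}$. Hence the two dimensions $\dim M^{G_\partial}$ add up to at most $2\dim M^{G_\Omega}$.
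\qed

\begin{lem}\label{lem:tame}
Suppose that $\sigma_M=0$ identically. If $\Omega$ is a disc, $M$ is constant. If $\Omega$ is an annulus, the monodromy group of $M$ is cyclic of order prime to $p$.
\end{lem}
\pf
Let $R$ be the regular representation of the monodromy group of $M$. Then $\sigma_R=0$. On a disc, $\rank R=\chi_c(\Omega,R)\le h^2_c=1$. On an annulus, Lemma \ref{lem:ends} for $R$ shows that $G_\partial$ maps onto the monodromy group, and $P$ acts trivially.
\qed

Let $G_\Omega^w$ be the subgroup of $G_\Omega$ generated by the elements of $p$-power order. By Lemma \ref{lem:tame}, $G_\Omega/G_\Omega^w$ is trivial on a disc and cyclic on an annulus. In the second case it corresponds to a Kummer cover $z^{1/m}$.

\begin{prop}\label{prop:line}
Put $W=V\oplus\End V$, $W_1=\End W$ and $W_2=\End W_1$. Suppose that $W_2$ satisfies $(*)$ and that $G^w_\Omega\neq1$. Then $W$ contains a $G_\Omega^w$-stable line on which $G^w_\Omega$ acts non-trivially.
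\end{prop}
\pf
Take $P\subset G_\partial$ at the outer end. The projector of $W_1$ onto $W_1^P$ commutes with $G_\partial$. By Lemma \ref{lem:ends}, it commutes with $G_\Omega$. So $W_1^P$ is a local system on $\Omega$, and its Swan function vanishes near the outer end.

This function vanishes identically. On a disc, it is non-decreasing. On an annulus, $W_1^P$ is a subquotient of $W_2$, because $W_1$ contains the trivial representation. Its Swan function is then linear, by additivity and convexity.

By Lemma \ref{lem:tame}, $G^w_\Omega$ acts trivially on $W_1^P$. That is,
\[
\End_P(W)=\End_{G_\Omega^w}(W).
\]
Every $P$-submodule of $W$ is the image of an idempotent, so it is $G_\Omega^w$-stable. If $P$ were trivial, $G^w_\Omega$ would act on $W$ by scalars. It would then be trivial, since it fixes $\mathrm{id}_V$.

So $V$ contains a non-trivial irreducible $P$-module $V_0$. If $\dim V_0=1$, we take this line. Otherwise $V_0$ is induced from a normal subgroup of index $p$. Then $V_0\simeq V_0\otimes\chi$ for a non-trivial character $\chi$ of $P$, and this gives the required line in $\End V_0\subset\End V$.
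\qed

\subsection{The Fourier transform}

\begin{lem}\label{lem:fourier}
Let $M$ be a local system on $C$. Let $\Omega\subset C^{\an}$ be mapped isomorphically by $z$ onto $\{|z-a|<\rho\}$. Let $\cH$ be the completion of $F(\xi)$ for the Gauss norm of radius $1/\rho$. If $H^1_c(\Omega,M)\neq0$, then the Galois module
$H^1_c\bigl(C_{\cH^{\alg}},M\otimes\AS(\xi z)\bigr)$
of $\cH$ contains the character $\AS(a\xi)$.
\end{lem}
\pf
Let $F'$ be the completion of $\cH^{\alg}$. Algebraic and analytic cohomology with compact support agree, and they are invariant under extension of algebraically closed fields \cite[Chapter 7]{Be}. The complement of $\Omega_{F'}$ in $C_{F'}^{\an}$ is connected and not compact, so a local system on it has no section with compact support. We get a Galois equivariant injection
\[
H^1_c\bigl(\Omega_{F'},M\otimes\AS(\xi z)\bigr)\hookrightarrow H^1_c\bigl(C_{F'},M\otimes\AS(\xi z)\bigr).
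\]
On $\Omega_{\cH}$ we have $|\xi(z-a)|<1$. The series $\sum_m(\xi(z-a))^{p^m}$ converges there and trivializes $\AS(\xi(z-a))$. So the left side is $H^1_c(\Omega,M)\otimes\AS(a\xi)$, with trivial action on the first factor.
\qed

\section{Places}\label{sec:places}

\subsection{Reduction to a local statement}

\subsubsection{Standard objects}

Let $n\geq2$, and assume Theorem \ref{thm:seq} in smaller dimensions. Let $L$ be bounded on an $n$-dimensional variety $U$. We choose a countable algebraically closed subfield $k_0\subset k^*$ over which $U$ is defined. Objects defined over $k_0$ are called \emph{standard}. We also choose a countable set $\cB\ni L$ of bounded sequences on smooth connected standard varieties. We require the following.
\begin{description}
\item[(B1)] $\cB$ contains $\AS(f)$ for standard $f$. It is stable under direct sums, tensor products, duals and standard pull-backs.
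\item[(B2)] For a member $M$ of $\cB$ on a standard curve fibration $f$, the open set in Proposition \ref{prop:direct} can be chosen standard, and the restriction of $R^1f_!M$ to it belongs to $\cB$.
\item[(B3)] Each member of $\cB$ on a variety of dimension less than $n$ is tamified by a standard finite extension.
\end{description}
Such a pair $(k_0,\cB)$ exists. Each instance of a requirement is met by adding finitely many elements to $k_0$ or to $\cB$, and we take the union of countably many such enlargements.

\subsubsection{Statement}

Let $K$ be a function field over $k_0$. Let $\KK$ be its algebraic closure in the ultraproduct of the fields $K_i^{\alg}$. It is countable. A \emph{place} of $K$ is a sequence $v=(v_i)$ of divisorial valuations of $K_i^{\alg}$, which we view as real absolute values. It induces a valuation of $\KK$, trivial on $k_0$, which we also denote by $v$. Its values lie in the ultrapower of $\RR$.

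We call $v$ \emph{good} if the following holds. For every $M\in\cB$ living on a model of a finite extension of $K$ in $\KK$, there is a further finite extension $K'\subset\KK$ such that $M_i$ is tame at $v_i$ over $K'_i$ for almost all $i$.

\begin{prop}\label{prop:good}
Every place of a standard function field of transcendence degree $n$ is good.
\end{prop}

The proof is completed in \S\ref{ss:end}. The proposition implies Theorem \ref{thm:seq}, by the next lemma applied to a tower which exhausts $\KK$.

\begin{lem}\label{lem:compact}
Let $K=k_0(U)$, and let $K^{(1)}\subset K^{(2)}\subset\cdots$ be finite extensions of $K$ in $\KK$. Suppose that $L$ is tame at each place over some $K^{(m)}$. Then some $K^{(m)}$ tamifies $L$.
\end{lem}
\pf
Suppose not. Let $A_m$ be the set of $i$ for which $K_i^{(1)}\subset\dots\subset K_i^{(m)}$ are defined and $K_i^{(m)}$ does not tamify $L_i$. It belongs to the ultrafilter. Let $m(i)$ be the largest $m\le i$ with $i\in A_1\cap\dots\cap A_m$. Choose $v_i$ at which $L_i$ is not tame over $K_i^{(m(i))}$. For each $m$ we have $m(i)\ge m$ for almost all $i$. So the place $(v_i)$ contradicts the hypothesis.
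\qed

\subsection{Places with transcendental residue field}

\begin{lem}\label{lem:generic}
Let $\trdeg K=n$. If the residue field of $v$ on $\KK$ is not $k_0$, then $v$ is good.
\end{lem}
\pf
Let $M\in\cB$ live on a model $U$ of $K$. There is $\lambda\in K$ such that $v$ is trivial on $k_0(\lambda)$. After extending $K$ and shrinking $U$, we may assume that $U$ is affine and smooth, with geometrically connected fibers, over a smooth affine standard curve $B$, and that $v$ is trivial on $k_0(B)$.

Choose $b\in B(k^*)$ generic over $k_0$. By the induction hypothesis, $M$ becomes tame on an snc alteration of $U_b$. We spread this out over $k_0$ and obtain:
\begin{itemize}
\item a smooth connected standard variety $S$ dominating $B$, with a point $s\in S(k^*)$ above $b$ which is generic over $k_0$;
\item a standard smooth projective morphism $Y\to S$ with a relative simple normal crossing divisor $H$;
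\item a standard morphism $Y\setminus H\to U\times_BS$ which is an snc alteration on each fiber, such that $M_i$ is tame on the fiber at $s_i$.
\end{itemize}

The general one-dimensional linear sections of the fibers, with $H$ removed, form a standard curve fibration over a variety $\widetilde S$ dominating $S$. By (B2), the Swan conductor of $M_i$ on these curves is constant over a standard dense open subset of $\widetilde S$. That subset has a $k^*$-point above $s$, so the constant is zero. By (F1), $M_i$ is tame on the geometric generic fiber of $Y_i\to S_i$. An algebraic extension of the constant field does not change inertia groups. Hence $M_i$ is tame along $H_i$.

Choose a smooth connected affine standard curve $B'\subset S$ dominating $B$. Put $Y'=Y\times_SB'$, and embed $K'=k_0(Y')$ in $\KK$ over $K$. The valuation $v$ is trivial on $k_0(B')$, and $Y'$ is proper over $B'$. So $v_i$ has a center on $Y'_i$. By Abhyankar's lemma, $M$ is tame at $v$ over $K'$.
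\qed

\subsection{Gauss valuations}

Let $F_i$ be fields as in \S\ref{sec:discs}, and let $F^*$ be their ultraproduct. It is an algebraically closed valued field, in general of infinite height.

\subsubsection{Inertia groups}

\begin{lem}\label{lem:gauss}
Let $F'$ be an algebraically closed valued field, let $E/F'(z)$ be finite Galois, and let $\rho\in|F'^\times|$. Consider the extensions to $E$ of the Gauss valuation of radius $\rho$, their inertia groups, and the values $\delta(g)$ for $g\ne1$.
\begin{enumerate}
\item The values $\delta(g)$ lie in $\log|F'^\times|$. None of these data changes when $F'$ is replaced by an algebraically closed valued extension.
\item If $F'\subset F^*$, the extensions and inertia groups are those of $E_i/F_i(z)$ for almost all $i$, and $\delta(g)$ is the class of the corresponding sequence of real numbers.
\end{enumerate}
\end{lem}
\pf
We may assume $\rho=1$. Let $\kappa$ be the residue field of $F'$, and let $y_1,\dots,y_m$ be the extensions. The Gauss valuation is defectless \cite[Theorem 1.1]{Ku1} and its value group is divisible. So the residue degrees of the $y_j$ add up to $[E:F'(z)]$. Each residue extension is simple, since $\kappa(z)$ is a function field in one variable over a perfect field.

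By approximation, choose $\theta\in E$, integral at all $y_j$, whose residues generate these extensions and have pairwise distinct minimal polynomials $\Phi_j$. The characteristic polynomial of $\theta$ reduces to $\prod\Phi_j$. The $\Phi_j$ remain irreducible and distinct after any extension of $\kappa$. In case 2, the same holds over the residue field of $F_i$ for almost all $i$, by the Bertini--Noether theorem.

Over each of these fields, therefore, $\theta$ generates the integral closure of the Gauss valuation ring, and the extensions correspond to the $\Phi_j$. An element $g$ lies in the inertia group of $y_j$ exactly when $|g\theta-\theta|_{y_j}<1$. In that case $\delta(g)=-\log|g\theta-\theta|_{y_j}$. Both assertions follow.
\qed

\subsubsection{Rigidity of Artin--Schreier sheaves}

\begin{lem}\label{lem:rigid}
Let $F'\subset F^*$ be an algebraically closed, non-trivially valued subfield. Let $E/F'(z)$ be finite Galois, and let $\rho\in|F'^\times|$. Let $f=\sum_{p\nmid m}c_mz^m$ be a Laurent polynomial over $F^*$. Suppose that, for almost all $i$, $\AS(f_i)$ becomes unramified over $E_i$ above the Gauss point of radius $\rho_i$. Then there are $c'_m\in F'$ with $|c_m-c_m'|\rho^m\le1$.
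\end{lem}
\pf
We may assume $\rho=1$. Let $F''\supset F^*$ be an algebraically closed valued field which is sufficiently saturated and homogeneous over $F'$, and let $\cO$ be its valuation ring. Let $A$ be the group of Laurent polynomials over $F''$, with exponents prime to $p$, whose Artin--Schreier character becomes unramified over $EF''$ above the Gauss valuation. By Lemma \ref{lem:gauss}, $f\in A$.

The group $A$ is stable under $\Aut(F''/F')$. Each of its elements gives a character of the finite inertia group of $EF''/F''(z)$. As in (\ref{eq:AS}), this character is trivial exactly when the coefficients lie in $\cO$. Hence the ball $c_m+\cO$ has a finite orbit under $\Aut(F''/F')$.

The union of this orbit is definable and invariant, so it is definable over $F'$. By Robinson's model completeness theorem \cite{Ro}, $F''$ is an elementary extension of $F'$. So every ball in the orbit contains a point of $F'$.
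\qed

\section{Tameness at a place}\label{sec:local}

\subsection{The three cases}

We now prove Proposition \ref{prop:good}. Let $v$ be a place of $K$, and let $L\in\cB$ live on a model $U$ of $K$. By Lemma \ref{lem:generic}, we may assume that the residue field of $v$ is $k_0$.

The valuation $v$ has finite height on $\KK$. Let $v^1$ be its coarsening of height one. It is obtained by dividing $\log|\KK^\times|$ by its largest proper convex subgroup $\Delta$. Let $\kappa(v^1)$ be its residue field. We use induction on the transcendence defect
\[
d(v)=n-\dim_\QQ v^1(\KK^\times)-\trdeg_{k_0}\kappa(v^1)\ \geq\ 0.
\]

Choose a transcendence basis $y_1,\dots,y_n$ of $K$ as follows. Start with elements whose residues form a transcendence basis of $\kappa(v^1)$. Continue with elements whose values form a basis of $v^1(\KK^\times)$. End with $d(v)$ further elements. Put $K_0=k_0(y_1,\dots,y_{n-1})$, and let $F$ be its algebraic closure in $\KK$. There are three cases.
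\begin{description}
\item[I.] $d(v)=0$ and $v^1$ is trivial on $F$.
\item[II.] $d(v)=0$ and $v^1$ is non-trivial on $F$. Then $v^1(F^\times)\neq v^1(\KK^\times)$.
\item[III.] $d(v)>0$. Then $\KK/F$ is immediate for $v^1$, and hence for $v$.
\end{description}

Since $n\ge2$ and the residue field is $k_0$, the valuation $v$ is non-trivial on $F$. Let $F_i$ be the completion of $K_{0,i}^{\alg}$ at $v_i$. Then $F\subset F^*$. Put $\Gamma=\log|F^\times|$. Points of $F$, radii in $|F^\times|$ and elements of $\Gamma$ are also called standard. In cases II and III, any positive element of $\Gamma\setminus\Delta$ has a finite multiple exceeding any given element of $\Gamma$.

\subsection{Charts}

\subsubsection{Coordinates}

For a finite extension $K'\subset\KK$ of $K$, the field $K'F$ is the function field of a smooth affine $F$-curve $C$. We shrink $C$ freely, and we assume that it maps to $U$. It gives curves $C_i$ over $F_i$, and $v_i$ gives a point $x_i\in C_i^{\an}$.

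\begin{lem}\label{lem:hens}
There is $z\in F(C)$ such that $F(C)$ lies in the henselization of $F(z)$ at $v$. In case I, we can take a local parameter at the center $c$ of $v^1$ on the compactification of $C$. In case II, we have $v^1(z)\notin v^1(F^\times)$.
\end{lem}
\pf
In case III this is henselian rationality \cite[Theorem 1.1]{Ku2}. In the other cases, $v(F(C)^\times)/v(F^\times)$ is finitely generated, torsion free and of rank one. Take $z$ whose value generates it. Then $F(C)/F(z)$ is immediate, and $F(z)$ is defectless by \cite[Theorem 1.1]{Ku1}.
\qed

A \emph{standard domain} for $z$ is a set of the form
\[
\text{I: }\{0<|z|<\rho\},\qquad \text{II: }\{\rho_1<|z|<\rho_2\},\qquad \text{III: }\{|z-a|<\rho\},
\]
with standard radii and center, whose defining inequalities hold at $v$. These domains form a filtered system, and each finite subset of $F$ is avoided by one of them. In case III this holds because the extension is immediate. There we translate $z$ by a standard constant whenever convenient.

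In cases II and III, every standard domain contains two concentric standard domains such that the logarithms of corresponding radii differ by elements outside $\Delta$. We say that the smaller one lies in the larger \emph{with a wide margin}. In case II this holds because $v^1(F^\times)$ is dense in $\RR$ and does not contain $v^1(z)$. In case III it holds because $v^1(z-a)$ has no maximum for $a\in F$.

\subsubsection{Existence of charts}

A \emph{chart} on $C$ is a sequence $\Omega=(\Omega_i)$ of open sets with $x_i\in\Omega_i\subset C_i^{\an}$, such that $\Omega_i$ is a connected component of the preimage of a standard domain under a function $z$ as in Lemma \ref{lem:hens}, and $z$ maps it isomorphically onto that domain.

\begin{lem}\label{lem:chart}
Every $C$ has charts. If $\Omega$ is a chart on $C$ and $C'$ is a curve with $F(C)\subset F(C')\subset\KK$, then all sufficiently small charts on $C'$ map into $\Omega$.
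\end{lem}
\pf
Let $h\in F(z)^\times$. On a standard domain without zeros or poles of $h$, we have $|h|=|b||z|^m$ with $b\in F$, and $m=0$ in case III. So an inequality $|h|<1$ or $|h|\leq1$ which holds at $v$ holds on a small standard domain.

The local degree of $F(C)/F(z)$ at $v$ is one. Choose $\theta\in F(C)$ with residue $0$ at $v$ and residue $1$ at the other extensions of $v|_{F(z)}$. Its characteristic polynomial $\Phi$ has integral coefficients and reduces to $T(T-1)^e$. Hence $\theta$ generates $F(C)$, and $|\Phi(0)|<1=|\Phi'(0)|$. These inequalities hold on a standard domain. There Hensel's lemma gives an analytic section of $z$ through $x_i$, and its image is a chart.

A standard point of the domain has finitely many preimages on the curve, all defined over $F$. One of them lies in $\Omega_i$ for almost all $i$. So charts contain $F$-points.

Now take a chart on $C'$, with coordinate $z'$, on which $z$ has no zero or pole. On it $|z|=|b||z'|^m$, where $|m|$ is at most the degree of $z$. Evaluating at an $F$-point shows that $|b|$ is standard. So the inequalities defining the domain of $\Omega$ hold on a smaller chart. That chart maps into $\Omega$, since it is connected and contains $x_i$.
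\qed

We write $G_\Omega$ for the sequence of monodromy groups of $L_i$ on $\Omega_i$, based at the geometric point given by $v_i$. If $\Omega'$ maps into $\Omega$, then $G_{\Omega'}\subset G_\Omega$ and $G^w_{\Omega'}\subset G^w_\Omega$.

\subsubsection{Standard radii}

\begin{lem}\label{lem:standard}
Let $\Omega$ be a chart, and let $t\in\Gamma$ be such that $\eta_t\in\Omega$. There is a finite Galois extension $E/F(z)$ such that the inertia action at $\eta_t$ on $L_i$ factors through the inertia group of $E_i$. In particular its image has bounded order. Moreover, $\sigma_M(t)\in\Gamma$ for every sequence $M$ of representations of $G_\Omega$ of bounded dimension.
\end{lem}
\pf
The points $\eta_t$ define a place with transcendental residue field. It is good by Lemma \ref{lem:generic}. Take a standard extension over which $L$ is tame at this place, and let $E$ be the separable part of its normal closure over $F(z)$. The inertia group at $\eta_t$ is a pro-$p$ group, so over $E_i$ it acts trivially. By (\ref{eq:swan}), $\sigma_M(t)$ is a linear combination of the $\delta(g)$ with bounded integer coefficients. Now apply Lemma \ref{lem:gauss}.
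\qed

\subsubsection{Descent}

\begin{lem}\label{lem:descent}
If $G_\Omega$ has order prime to $p$ for some chart $\Omega$, then $L$ is tame at $v$ over a standard finite extension.
\end{lem}
\pf
Choose an $F$-point $b$ of $\Omega$. Choose a finite extension $K_0'$ of $K_0$ over which $C$, $z$, $b$ and the domain are defined. The pull-back $b^*L$ is a member of $\cB$ on a model of $K_0'$, which has dimension $n-1$. By (B3), we may enlarge $K'_0$ so that it is tame.

Let $\widehat K_i$ be the completion of $K'_{0,i}$ at $v_i$. The set $\Omega_i$ is defined over $\widehat K_i$, because it is the component containing $b$. Let $\widetilde G$ be the monodromy group of $L_i$ on this model. The group $G_\Omega$ is normal in $\widetilde G$. The quotient $\widetilde G/G_\Omega$ is a quotient of $\Gal(\widehat K_i^{\rm sep}/\widehat K_i)$, and the section $b$ shows that it is tamely ramified. The wild inertia group of $v_i$ over $K_0'(C)_i$ maps into that of $\widehat K_i$. So its image in $\widetilde G$ lies in $G_\Omega$, and is trivial.
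\qed

\subsection{Punctured discs}

Suppose that we are in case I. The valuation $v^1$ is divisorial on $K$. The corresponding standard divisor defines a place whose residue field has transcendence degree $n-1>0$. By Lemma \ref{lem:generic}, we can choose $C$ so that $L_i$ is tame at the point $c_i$.

Take a chart on $C$. Near $c_i$ the cover defined by $L_i$ is a Kummer cover, so $\sigma_L(t)=0$ for $t\ll0$, for each $i$. Fix a standard $t_0$ in the range of the chart. By Lemmas \ref{lem:convex} and \ref{lem:standard}, $\sigma_L$ vanishes for all $t$ below the standard number $t_0-\sigma_L(t_0)$. By Lemma \ref{lem:tame}, the monodromy group on this smaller punctured disc has order prime to $p$. Lemma \ref{lem:descent} finishes case I.

\subsection{Vanishing on small charts}

\subsubsection{Statement}

\begin{prop}\label{prop:vanish}
Suppose that we are in case II or III. Let $M$ be obtained from $L$ by direct sums, tensor products and duals. Every chart contains a smaller chart on which $M_i$ satisfies $(*)$ for almost all $i$.
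\end{prop}

\subsubsection{Proof for annuli}

In case II, put $\tau=\log|z|$ at $v$. Then $\tau\notin\Gamma$. The function $\sigma=\sigma_M$ is convex and non-negative, and it takes standard values at standard points. Shrink the chart with a wide margin. The difference quotients over the margins are bounded by a finite integer. So the slopes of $\sigma$ on the smaller chart lie in a fixed finite set of integers.

Among the standard points of this chart, choose $t_1<\tau$ with maximal right slope $s_1$, and $t_2>\tau$ with minimal left slope $s_2$. We claim that $s_1=s_2$.

Suppose that $s_1<s_2$. The two tangent lines
\[
l_j(t)=\sigma(t_j)+s_j(t-t_j)\qquad(j=1,2)
\]
meet at a point $t_0\in(t_1,t_2)$ which is standard. So $t_0\neq\tau$, and by symmetry we may assume $t_0<\tau$. Choose a standard $t\in(t_0,\tau)$. The maximality of $s_1$ gives $\sigma(t)=l_1(t)$. Convexity gives $\sigma(t)\geq l_2(t)>l_1(t)$, which is a contradiction. Hence $\sigma$ is linear on $[t_1,t_2]$.
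\qed

\subsubsection{Proof for discs}

In case III, suppose that $H^1_c$ is non-zero on every smaller chart. Since $F$ is countable, there is a cofinal sequence of standard discs
\[
D^{(j)}=\{|z-a^{(j)}|<\rho^{(j)}\}
\]
with strictly decreasing radii. No point of $F$ lies in all of them.

As in Lemma \ref{lem:compact}, choose $j(i)$ tending to infinity along the ultrafilter, such that $D_i^{(1)}\supset\dots\supset D_i^{(j(i))}$ have decreasing radii and $H^1_c(D_i^{(j(i))},M_i)\neq0$. Let $a_i$ and $\rho_i$ be the center and the radius of $D_i^{(j(i))}$. We obtain $a\in F^*$ and $\rho\in|F^{*\times}|$ such that the closed disc $\{|z-a|\le\rho\}$ lies in every $D^{(j)}$.

The curve $C$ and the function $z$ are defined over a finite extension $K_0'$ of $K_0$. They spread out to a standard curve fibration $Y\to B$ with $k_0(B)=K'_0$. Let $f:Y\times\Aff^1\to B\times\Aff^1$ be its base change, and let $\xi$ be the coordinate of $\Aff^1$. By (B1) and (B2),
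\[
\widehat M=R^1f_!\bigl(M\otimes\AS(\xi z)\bigr)
\]
is a member of $\cB$ on a standard open subset of $B\times\Aff^1$. This variety has dimension $n$.

The Gauss norms of radius $1/\rho_i$ on $F_i(\xi)$ define a place $u$ of $K_0'(\xi)$. We claim that it is good. By Lemma \ref{lem:generic}, we may assume that its residue field is $k_0$. Its coarsening $u^1$ of height one is a Gauss extension of its restriction to $F$. If that restriction is trivial, then $d(u)=0$. Otherwise the restriction is $v^1|_F$, and the extension raises either the rational rank or the residual transcendence degree by one. Since $\KK/F$ is immediate for $v^1$, we get $d(u)=d(v)-1$. In both cases $d(u)<d(v)$, and the claim follows by induction.

So there is a finite Galois extension $E/F(\xi)$ over which $\widehat M_i$ becomes unramified at the Gauss point of radius $1/\rho_i$. By Lemma \ref{lem:fourier}, the same holds for $\AS(a_i\xi)$.

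Choose $b\in F^*$ with $|b|=\rho$, taking $b\in F$ if $\rho$ is standard. Let $F'$ be the algebraic closure of $F(b)$ in $F^*$. Lemma \ref{lem:rigid} gives $a'\in F'$ with $|a-a'|\le\rho$. Thus $a'$ lies in every $D^{(j)}$, and so $a'\notin F$.

For any $e\in F$, choose $j$ with $e\notin D^{(j)}$. Then $|a'-e|=|a^{(j)}-e|$ is standard. Hence $F(a')$ has the same value group as $F$. The field $F'$ is algebraic over $F(a')$, so it also has this value group. Therefore $\rho$ is standard and $F'=F$. This contradicts $a'\notin F$.
\qed

\subsection{Characters}

\begin{prop}\label{prop:char}
Suppose that we are in case II or III. Let $\chi=(\chi_i)$ be a sequence of characters of $G_\Omega$ of $p$-power order. There is a chart $\Omega'$ mapping into $\Omega$ such that $\chi$ is trivial on $G_{\Omega'}$.
\end{prop}
\pf
We treat annuli. For discs, omit the inner radii and the negative powers of $z$.

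Choose standard $t_1<t_2$ in the range of the chart, on either side of $\log|z|$. By Lemma \ref{lem:standard}, there is $e$, independent of $i$, such that $\chi^{p^e}$ is unramified at $\eta_{t_1}$ and $\eta_{t_2}$. By Lemmas \ref{lem:convex} and \ref{lem:tame}, $\chi^{p^e}$ is trivial on the annulus between them. By induction on $e$, it suffices to treat characters of order $p$.

Choose standard $t_1<t_1'<t_2'<t_2$ in the range of the chart, with wide margins, such that $t_1'<\log|z|<t_2'$ at $v$. On the closed annulus $[t_1,t_2]$, write $\chi_i=\AS(f_i)$ with $f_i$ analytic. We may discard the constant term and any part of norm less than $1$, and we may replace $cz^{pm}$ by $c^{1/p}z^m$. So we may assume that $f_i=\sum_{p\nmid m}c_{m,i}z^m$ is a Laurent polynomial.

By Lemma \ref{lem:standard}, $\sigma_\chi(t_1)$ and $\sigma_\chi(t_2)$ are standard. By (\ref{eq:AS}), for $m>0$ we have
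\[
\log|c_m|+mt_2'\ \le\ \sigma_\chi(t_2)-m(t_2-t_2').
\]
Since the margin is wide, the right side is negative for all $m$ beyond a bound independent of $i$. The same argument at $t_1$ applies to $m<0$. On $[t_1',t_2']$ we may therefore discard all terms with $|m|$ beyond a fixed bound. Now $f=(f_i)$ is a Laurent polynomial over $F^*$.

By Lemma \ref{lem:standard}, we can apply Lemma \ref{lem:rigid} with $F'=F$. We use it at $t_2'$ for the coefficients with $m>0$, and at $t_1'$ for those with $m<0$. This gives $f'\in F[z,z^{-1}]$ with $|f-f'|<1$ on the open annulus $(t_1',t_2')$. On that annulus $\chi=\AS(f')$. Adjoin a root of $T^p-T-f'$ to $F(C)$, and take a small chart on the resulting curve.
\qed

\subsection{Proof of Proposition \ref{prop:good}}\label{ss:end}

Only cases II and III remain. Put $W=L\oplus\End L$. Among all charts on all curves $C$, choose $\Omega$ for which $\dim W^{G^w_\Omega}$ is maximal. Shrinking $\Omega$ preserves maximality. By Proposition \ref{prop:vanish}, we may assume that $\End\End W$ satisfies $(*)$.

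Suppose that $G^w_\Omega\neq1$ for almost all $i$. Proposition \ref{prop:line} gives a line in $W$ on which $G^w_\Omega$ acts by a non-trivial character $\chi$. Its order is a power of $p$, because $G^w_\Omega$ is generated by elements of $p$-power order.

Let $G'\subset G_\Omega$ be the stabilizer of $\chi$. It contains $G^w_\Omega$, and its index $m$ is at most $\dim W$. In case III we have $m=1$. In case II, $G'$ corresponds to the standard cover $z^{1/m}$. The group $G'/\ker\chi$ is a central extension of a cyclic group of order prime to $p$ by a $p$-group. So $\chi$ extends to a character of $G'$ of $p$-power order.

Pass to a chart on the cover $z^{1/m}$, and apply Proposition \ref{prop:char}. We obtain a chart $\Omega'$ such that $G^w_{\Omega'}$ fixes both $W^{G_\Omega^w}$ and the line. This contradicts maximality.

Hence $G_\Omega$ has order prime to $p$, and Lemma \ref{lem:descent} applies. This proves Proposition \ref{prop:good}, and with it Theorem \ref{thm:seq}.
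\qed

\section{Boundedness}

\subsection{Finite \'etale covers}\label{ss:etale}

\subsubsection{Statement}

\begin{thm}\label{thm:etale}
In Theorem \ref{thm:seq}, suppose that $U$ is affine. Then $K'$ can be chosen to be the function field of a finite \'etale cover of $U$.
\end{thm}

Choose an snc alteration on which $L$ is tame, and a countable algebraically closed field $k_0\subset k^*$ over which it is defined. Let $A$ be the coordinate ring of $U$ over $k_0$. There are a monic $\Phi\in A[T]$ and a non-zero multiple $h\in A$ of its discriminant such that, over $h\ne0$, the alteration is given by $\Phi=0$. By Abhyankar's lemma, at any valued point of $U$ with $h\neq0$, the pull-back of $L_i$ is tame over the splitting field of $\Phi$.

There are countably many standard finite \'etale covers. By Lemma \ref{lem:compact}, whose proof does not use $\cB$, it suffices to find one for each place $v$.

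Let $f$ have the largest absolute value at $v$ among a finite set of generators of $A$. If $|f|\le1$, then $v_i$ is centered on $U_i$ and $L_i$ is unramified at $v_i$. So we assume $|f|>1$. A quantity is \emph{moderate} if its absolute value lies between $|f|^{-N}$ and $|f|^N$ for some $N$ independent of $i$. The elements of $A$ which are not moderate form a prime ideal $\mathfrak p$. Let $\widehat K_i$ be the completion of $k_i(U_i)$ at $v_i$.

\subsubsection{Moving away from the discriminant}

\begin{lem}\label{lem:move}
There is a monic $\Psi\in A[T]$ with moderate discriminant such that $L_i$ is tame at $v_i$ over the splitting field of $\Psi$ over $\widehat K_i$.
\end{lem}
\pf
Choose \'etale coordinates $u_1,\dots,u_n$ on $\Spec A[1/g]$, with $g\notin\mathfrak p$. For $c\in k_0^n$, consider the Taylor expansion
\[
\gamma:A[1/g]\to A[1/g][\![t]\!],\qquad u_j\mapsto u_j+c_jt.
\]
The full Taylor series of $h$ at $\mathfrak p$ is non-zero. So for general $c$, the series $\gamma(h)$ has a coefficient outside $\mathfrak p$.

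By Hensel's lemma, for some $N$ these series converge for $|t|\le|f|^{-N}$, and the images of the generators are bounded there by $|f|^N$. They define a disc in an algebraic curve over $\widehat K_i$. Its center $x$ is the tautological point of $U_i(\widehat K_i)$.

At the Gauss point of radius $|f|^{-N-1}$, the norm of $\gamma(h)$ is moderate. So the roots of $\Phi$ there are bounded by a power of $|f|$, and their differences are moderate. Hence $\delta(\tau)\le N'\log|f|$ for every non-trivial $\tau$ in the inertia group of the splitting field, for some $N'$. It follows that $\sigma_L$ is at most a fixed multiple of $\log|f|$ at this radius. By Lemmas \ref{lem:convex} and \ref{lem:tame}, $L_i$ is geometrically constant on a concentric disc of moderate radius.

For large $m$, the point $x'$ given by $t=f^{-m}$ lies in that disc. So the fibers of $L_i$ at $x$ and $x'$ are isomorphic Galois modules of $\widehat K_i$. For large $m$, $h(x')$ is also moderate, because the first term of $\gamma(h)$ with a moderate coefficient dominates the others. Thus $L_i$ is tame at $v_i$ over the splitting field of $\Phi(x')\in\widehat K_i[T]$, and this polynomial has moderate discriminant.

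Truncating the Taylor series approximates its coefficients by elements of $A[1/fg]$, to within any prescribed power of $|f|^{-1}$. By Krasner's lemma, a sufficiently close approximation has the same splitting field. Rescaling $T$ by a power of $fg$ gives $\Psi$.
\qed

\subsubsection{Proof of Theorem \ref{thm:etale}}

Let $e=\deg\Psi$. For $m\geq 1$, the polynomial
\[
f^{pme}\,\Psi(Y^p/f^{pm})+Y\ \in\ A[Y]
\]
is monic with derivative $1$. So it defines a finite \'etale cover of $U$. With $Y=f^mZ$, its roots satisfy
\[
\Psi(Z^p)+f^{m-pme}Z=0.
\]
The roots of $\Psi$ are bounded by a power of $|f|$, and their differences are moderate. Hence, for large $m$ independent of $i$, each root $\theta$ of $\Psi$ is closer to some $Z^p$ than to the other roots of $\Psi$. By Krasner's lemma, $\theta\in\widehat K_i(Z)$. So $L$ is tame at $v$ over a Galois closure of this cover.
\qed

\subsection{Boundedness of classes of local systems}

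Let $U$ be a smooth connected variety over an algebraically closed field $k$ of characteristic $p$.

\begin{thm}\label{thm:general}
For a class $\cC$ of local systems of bounded rank on $U$, the following are equivalent.
\begin{description}
\item[(a)] For every smooth morphism $Y\to T$ of relative dimension one between $k$-schemes of finite type, and every morphism $Y\to U$, the numbers $\Sw(L|_{Y_t})$ are bounded for $L\in\cC$ and $t\in T(k)$.
\item[(b)] There is a family of snc alterations such that each $L\in\cC$ becomes tame on some $U_s$.
\end{description}
If $U$ is affine, they are also equivalent to the following.
\begin{description}
\item[(c)] There are a $k$-scheme $S$ of finite type and a finite \'etale cover of $U\times S$ such that each $L\in\cC$ becomes tame on one of its fibers.
\end{description}
\end{thm}
\pf
We take $k_i=k$. Assume (a), and suppose that (b) fails. Choose a countable algebraically closed subfield $k'\subset k$ over which $U$ is defined. There are countably many families of snc alterations defined over $k'$. Let $S_1,S_2,\dots$ be their bases. Finite disjoint unions of families are families. So we can choose $L_i\in\cC$ which is not tame on any fiber over $S_1(k),\dots,S_i(k)$.

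Every $k^*$-curve spreads out to a family as in (a), so $(L_i)$ is bounded. By Theorem \ref{thm:seq}, it becomes tame on an snc alteration over $k^*$. This alteration spreads out to a family over a finitely generated $k'$-subalgebra $R\subset k^*$, and $\Spec R$ is one of the $S_j$. The inclusion $R\subset k^*$ comes from $k'$-homomorphisms $R\to k$ for almost all $i$. So $L_i$ is tame on a fiber over $S_j(k)$ for almost all $i$, which is a contradiction. With Theorem \ref{thm:etale}, the same argument proves (c).

Conversely, assume (b) or (c), and suppose that $\Sw(L_i|_{Y_{t_i}})\to\infty$. The points $t_i$ define a $k^*$-curve $C\to U$, which we may take to be connected. The fibers on which the $L_i$ become tame define an alteration over $k^*$. Choose a curve in this alteration lying over $C$, shrink it, and pass to the separable part of its function field over that of $C$. We get a finite \'etale map $\pi$ onto an open subset of $C$ such that $\pi^*L_i$ is tame. Then
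\[
\Sw(L_i|_{C_i})\le\Sw(\pi_*\pi^*L_i)=\rank L_i\cdot\Sw(\pi_*\overline{\FF}_{\ell_i}),
\]
and the right side is bounded. This is a contradiction.
\qed

The class $\Loc(X,D,r)$ satisfies (a). Indeed, by Noetherian induction on $T$, the degree of $D$ on the smooth compactifications of the curves $Y_t$ is bounded. This proves Theorems \ref{thm:A} and \ref{thm:B}.

\subsection{Proofs of the corollaries}

\subsubsection{Proof of Corollary \ref{cor:inertia}}

The alterations in Theorem \ref{thm:A} have bounded degree. By Abhyankar's lemma, $L$ is tame at every valuation of $k(U_s)$. So a subgroup of bounded index in each wild inertia group of $k(U)$ acts trivially.

For curves, cover $U$ by finitely many affine open sets. The restriction of $\Loc(X,D,r)$ to each of them satisfies (a), and hence (c). Every curve meets one of these open sets. So $L|_C$ becomes tame on a cover of bounded degree of an open subset of $C$.
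\qed

\subsubsection{Proof of Corollary \ref{cor:groups}}

The first assertion is Theorem \ref{thm:A}. The image of $\pi_1(U_s)$ in $\Pi_s$ has bounded index, and it is a quotient of the tame fundamental group of $U_s$. By the tame Lefschetz theorem \cite[Proposition C.2]{Dr}, the latter is a quotient of the tame fundamental group of a general linear section of dimension one. This curve has bounded genus and a bounded number of punctures. So its tame fundamental group has a bounded number of generators.
\qed

\subsubsection{Proof of Corollary \ref{cor:isoc}}

Twist each irreducible constituent of the isocrystal by a character of the finite ground field, so that its determinant has finite order. By \cite[Theorem 4.2]{AE}, it then has an $\ell$-adic companion. Let $L$ be the direct sum of these companions.

On every smooth curve, a constituent and its companion have the same $L$-function, and hence the same Euler characteristic. By the Grothendieck--Ogg--Shafarevich formula and its $p$-adic analogue \cite{CM}, $\Sw(L|_C)$ equals the total irregularity of the isocrystal on $C$. So the local systems $L$ satisfy (a). If $L$ is tame on $U_s$, the isocrystal has irregularity zero on every curve in $U_s$.
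\qed

\begin{thebibliography}{HT2}

\bibitem[AE]{AE} T. Abe and H. Esnault, \emph{A Lefschetz theorem for overconvergent isocrystals with Frobenius structure}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[Ba]{Ba} A. Bah, \emph{Variation of the Swan conductor of an $\FF_\ell$-sheaf on a rigid annulus}, arXiv:2201.12820.

\bibitem[Be]{Be} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[CM]{CM} G. Christol and Z. Mebkhout, \emph{Sur le th\'eor\`eme de l'indice des \'equations diff\'erentielles $p$-adiques IV}, Invent. Math. 143 (2001).

\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[DS]{DS} L. van den Dries and K. Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. 76 (1984).

\bibitem[Dr]{Dr} V. Drinfeld, \emph{On a conjecture of Deligne}, Mosc. Math. J. 12 (2012).

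\bibitem[EK]{EK} H. Esnault and M. Kerz, \emph{A finiteness theorem for Galois representations of function fields over finite fields (after Deligne)}, Acta Math. Vietnam. 37 (2012).

\bibitem[ES]{ES} H. Esnault and V. Srinivas, \emph{Bounding ramification by covers and curves}, arXiv:2008.09060.

\bibitem[HT1]{HT1} H. Hu and J.-B. Teyssier, \emph{Estimates for Betti numbers and relative Hermite--Minkowski theorem for perverse sheaves}, arXiv:2502.11060.

\bibitem[HT2]{HT2} H. Hu and J.-B. Teyssier, \emph{Characteristic cycle and wild Lefschetz theorems}, arXiv:2502.11064.

\bibitem[Hu]{Hu} R. Huber, \emph{Swan representations associated with rigid analytic curves}, J. Reine Angew. Math. 537 (2001).

\bibitem[Ke1]{Ke1} K. S. Kedlaya, \emph{More \'etale covers of affine spaces in positive characteristic}, J. Algebraic Geom. 14 (2005).

\bibitem[Ke2]{Ke2} K. S. Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals, IV: local semistable reduction at nonmonomial valuations}, Compos. Math. 147 (2011).

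\bibitem[KS]{KS} M. Kerz and A. Schmidt, \emph{On different notions of tameness in arithmetic geometry}, Math. Ann. 346 (2010).

\bibitem[Ku1]{Ku1} F.-V. Kuhlmann, \emph{Elimination of ramification I: the generalized stability theorem}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem[Ku2]{Ku2} F.-V. Kuhlmann, \emph{Elimination of ramification II: henselian rationality}, Israel J. Math. 234 (2019).

\bibitem[La]{La} G. Laumon, \emph{Semi-continuit\'e du conducteur de Swan (d'apr\`es P. Deligne)}, Ast\'erisque 82--83 (1981).

\bibitem[Mo]{Mo} T. Mochizuki, \emph{Algebraic integrable connections with bounded irregularity}, arXiv:2603.02750.

\bibitem[Ra]{Ra} L. Ramero, \emph{Local monodromy in non-archimedean analytic geometry}, Publ. Math. IH\'ES 102 (2005).

\bibitem[Ro]{Ro} A. Robinson, \emph{Complete theories}, North-Holland, 1956.

\bibitem[Sa]{Sa} T. Saito, \emph{Wild ramification and the cotangent bundle}, J. Algebraic Geom. 26 (2017).

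\bibitem[Te]{Te} M. Temkin, \emph{Inseparable local uniformization}, J. Algebra 373 (2013).

\bibitem[We]{We} S. Wewers, \emph{Swan conductors on the boundary of Lubin--Tate spaces}, arXiv:math/0511434.

\end{thebibliography}

\end{document}
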